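# The Riemann–Hilbert correspondence for regular holonomic logarithmic $\mathcal D$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the logarithmic Riemann–Hilbert correspondence conjectured by Koppensteiner and Talpo. On any smooth idealized log space, analytic or algebraic, the graded de Rham functor identifies the derived category of regular holonomic logarithmic $\mathcal D$-modules with a category of constructible complexes on the Kato–Nakayama space. Modules correspond to complexes which are perverse on each log stratum. We also give a topological criterion for the lattices of a regular holonomic $\mathcal D$-module to be logarithmically holonomic.

**Contents.** Introduction · 1. Regular holonomic logarithmic modules · 2. Euler–Koszul complexes · 3. Constructible graded sheaves · 4. The graded de Rham functor · 5. Holonomic lattices · 6. The Riemann–Hilbert correspondence · 7. The algebraic case · Appendix

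## Introduction

The Riemann–Hilbert correspondence of M. Kashiwara [Ka84] and Z. Mebkhout [Me] describes regular holonomic $\mathcal D$-modules by constructible sheaves. When a variety $X$ has a boundary and only vector fields tangent to it are allowed, ordinary sheaves carry too little information. On a disc, the logarithmic connections $\mathcal O z^\mu$, $\mu\in\mathbb Z$, are pairwise non-isomorphic and have the same monodromy. K. Kato and C. Nakayama [KN] attached to $X$ a real blow-up $\tau:X_{\log}\to X$. A. Ogus [Og] then classified the $\mathcal O$-coherent logarithmic connections by sheaves on $X_{\log}$ which are graded by exponents and are modules over a sheaf of graded rings $\mathbb C^{\log}_X$. The algebraic counterpart is due to P. Achinger [Ac].

C. Koppensteiner and M. Talpo [KT] introduced *holonomic logarithmic $\mathcal D$-modules*. They conjectured that the correspondence extends to an equivalence between regular holonomic modules and perverse sheaves on $X_{\log}$, both notions remaining to be defined. Koppensteiner [Ko] constructed the expected functor $\Phi$, and proved that it has finitely generated stalks and commutes with duality. For normal crossing divisors, L. Wu and P. Zhou [WZ] and Wu [Wu21] proved comparison and constructibility theorems for logarithmic de Rham complexes of lattices. Wu also asked how lattices are related to holonomic logarithmic modules. To our knowledge, full faithfulness of $\Phi$ and its image were known only for $\mathcal O$-coherent connections or for trivial log structures.

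In this paper we define the two categories and prove the conjecture, in the generality of [KT]. Thus $X$ may have toric singularities and may be non-reduced.

Let us describe the result. A holonomic module is *regular* if its restriction to each log stratum is regular in the classical sense, including along the boundary of the stratum. A complex of graded $\mathbb C^{\log}_X$-modules is *constructible* if it satisfies three conditions:

- it is locally constant along an analytic stratification, with finitely generated stalks;
- its monodromy along the fibers of $\tau$ is prescribed by the grading, up to a unipotent factor;
- inverting a monomial agrees with taking the direct image from the open set where this monomial does not vanish.

We prove that
$$\Phi:D^b_{\rm rh}(\mathcal D_X)\xrightarrow{\ \sim\ }D^b_{\rm c}(\mathbb C^{\log}_X)$$
is an equivalence, and that modules correspond to the complexes which are perverse on every log stratum (Theorems 6.2 and 7.1).

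Near a corner of the boundary, $\Phi$ is a simultaneous specialization along all boundary components, graded by the characters of the torus acting on the normal directions. Such a specialization has finiteness properties only for special sheaves; compare the theory of morphisms without slopes [Ma], [Koc]. The main point for essential surjectivity is that our three conditions force this special behavior, although they do not mention characteristic varieties. It follows from a topological characterization of holonomic lattices (Theorem 5.2), which also answers Wu's question for regular modules.

The proof uses the classical correspondence, C. Sabbah's functional equation [Sa], and V. Ginzburg's formula for the characteristic variety of a lattice [Gi], [Wu21]. To treat toric singularities we adapt the Euler–Koszul complexes and toric filtrations of [MMW]. The idea of comparing supports in the space of exponents with the cohomology of rank one twists appears in [BVWZ] and [Wu26].

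In Section 1 we define regularity, and in Section 2 we relate logarithmic modules to ordinary ones. Section 3 introduces constructible graded sheaves. Full faithfulness is proved in Section 4, the criterion for lattices in Section 5, and the equivalence in Section 6. Section 7 treats schemes, and the Appendix contains two technical lemmas. For $\mathcal D$-modules we refer to [HTT], for sheaves to [KS], and for logarithmic geometry to [KT], [Og].

## 1. Regular holonomic logarithmic modules

In Sections 1–6, $X$ is a smooth idealized log analytic space of logarithmic dimension $n$. A *chart at $x$* identifies a neighborhood of $x$ with an open subset of $Y\times A_{P,K}$, with $x\in Y\times\{0\}$. Here:

- $Y$ is open in $\mathbb C^d$, with coordinates $y$;
- $P$ is a sharp fine saturated monoid of rank $r=n-d$, and $K\subsetneq P$ is an ideal;
- $A_{P,K}$ is the analytic spectrum of $R=\mathbb C[P]/(K)$, with monomials $z^p$.

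In local arguments we shrink $X$ and $Y$ freely. Set $P_{\mathbb C}=P^{\rm gp}\otimes\mathbb C$. The ring $\mathcal D_X$ is generated by $\mathcal O_X$, the $\partial_y$ and commuting operators $\theta_v$, linear in $v\in P_{\mathbb C}^\vee$, with $[\theta_v,z^p]=\langle v,p\rangle z^p$. The symbols of $(\partial_y,\theta)$ are fiber coordinates $(\eta,\xi)\in\mathbb C^d\times P_{\mathbb C}$ on the logarithmic cotangent bundle. Fix non-zero generators $m_1,\dots,m_k$ of $P$. The functions $w_i=z^{m_i}$ embed $X$ as a closed subspace of an open set $W\subset Y\times\mathbb C^k$.

By a face we mean a face $\sigma$ of $P$ disjoint from $K$. Let $I_\sigma=(z^p;\ p\notin\sigma)$, let $X_\sigma$ be its zero set, and put $I=I_{\{0\}}$. For $p\in P$ let $j_p:U_p=\{z^p\ne0\}\hookrightarrow X$. Set
$$m_\sigma=\sum_{m_i\in\sigma}m_i,\qquad w^\sigma=\prod_{m_i\in\sigma}w_i,\qquad U_\sigma=U_{m_\sigma},\qquad S_\sigma=X_\sigma\cap U_\sigma .$$
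The $S_\sigma$ are the log strata, and $S_{\{0\}}=Y$. We write $\sigma_{\mathbb C}$ for the span of $\sigma$ and $\sigma^\perp$ for its annihilator.

For $\lambda\in P_{\mathbb C}$, the *twist* $\mathcal M(\lambda)=\mathcal Mz^\lambda$ is $\mathcal M$ with $\theta_v$ replaced by $\theta_v+\langle v,\lambda\rangle$. The map $z^p:\mathcal M(\lambda+p)\to\mathcal M(\lambda)$ is $\mathcal D_X$-linear.

The Rees ring of $I_\sigma\mathcal D_{X,x}$ is a quotient of an iterated skew polynomial ring over $\mathcal D_{X,x}$, so it is Noetherian. The Artin–Rees lemma therefore gives the following fact for coherent $\mathcal M$.

**(AR)** *A coherent subquotient of $\mathcal M$ killed by a power of $I_\sigma$ is locally a subquotient of some $\mathcal M/I_\sigma^a\mathcal M$.*

Note also that $I_\sigma^a\mathcal M/I_\sigma^{a+1}\mathcal M$ is a quotient of a finite sum of modules $(\mathcal M/I_\sigma\mathcal M)(p)$, where each $p$ is a sum of $a$ elements of $P\setminus\sigma$.

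A coherent module $\mathcal M$ is *holonomic* in the sense of [KT] if $\dim\operatorname{Ch}(\mathcal M)|_S\le\dim S$ for every log stratum $S$. This property is stable under coherent subquotients, extensions and twists.

**Lemma 1.1.** *Let $\mathcal M$ be holonomic with $I\mathcal M=0$. Then $\operatorname{Ch}(\mathcal M)$ is a conic Lagrangian subset of $T^*Y=\{\xi=0\}$, and $\mathcal M$ is a holonomic $\mathcal D_Y$-module. Locally it is a finite extension of modules on which $\theta$ acts by a scalar $\mu\in P_{\mathbb C}$.*

**Proof.** We have $\mathcal D_X/I\mathcal D_X=\mathcal D_Y[\theta]$ with $\theta$ central. Let $\mathbb T$ be the complex torus with character group $P^{\rm gp}$. Then $\mathcal O_{Y\times\mathbb T}\otimes_{\mathcal O_Y}\mathcal M$ is a coherent $\mathcal D_{Y\times\mathbb T}$-module with characteristic variety $\operatorname{Ch}(\mathcal M)\times\mathbb T$. Hence it is holonomic, and the Liouville form $\eta\,dy+\xi\,d\log z$ vanishes on this variety. This gives the first assertion.

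The $\xi_v$ are then nilpotent on $\operatorname{gr}\mathcal M$, so $\mathcal M$ is coherent and holonomic over $\mathcal D_Y$. Finally, the endomorphism algebra of a germ of a holonomic module is finite dimensional. $\square$

We call these $\mu$ the *eigenvalues* of $\mathcal M$. The same term applies, by filtration, to holonomic modules killed by a power of $I$.

Give $X_\sigma$ its toric log structure, so that $\mathcal D_{X_\sigma}=\mathcal D_X/(I_\sigma,\theta_{\sigma^\perp})$. A *meromorphic module* on $X_\sigma$ is a coherent module over $\mathcal D_\sigma^*=\mathcal D_{X_\sigma}[z^{-m_\sigma}]$. After a monomial change of generators of $\mathcal O_W[1/w^\sigma]$, the submanifold $S_\sigma$ is defined by coordinate equations. Hence Kashiwara's equivalence holds: the direct image $\iota_+$ identifies meromorphic modules with coherent $\mathcal D_W[1/w^\sigma]$-modules supported on $X_\sigma$, compatibly with $R\mathcal Hom$.

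A meromorphic module $\mathcal B$ is *regular* if $\iota_+\mathcal B$ is a regular holonomic $\mathcal D_W$-module. A *lattice* of $\mathcal B$ is a coherent $\mathcal D_{X_\sigma}$-submodule $\mathcal N$ with $\mathcal N[z^{-m_\sigma}]=\mathcal B$. Lattices exist locally.

The classical correspondence on $W$ identifies regular meromorphic modules with the perverse sheaves on $S_\sigma$ which are constructible for an analytic stratification of $X_\sigma$. For regular $\mathcal B,\mathcal B'$ and $j:S_\sigma\hookrightarrow X_\sigma$, it gives
$$R\mathcal Hom_{\mathcal D^*_\sigma}(\mathcal B,\mathcal B')\simeq Rj_*j^{-1}R\mathcal Hom_{\mathcal D^*_\sigma}(\mathcal B,\mathcal B').\tag{1.1}$$

**Lemma 1.2.** *Let $\mathcal M$ be holonomic. Then $\mathcal M_\sigma=(\mathcal M/I_\sigma\mathcal M)[z^{-m_\sigma}]$ is locally a finite extension of twists $\mathcal B(\mu)$ of meromorphic modules such that $\iota_+\mathcal B$ is holonomic.*

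**Proof.** A complement of $\sigma^\perp$ gives $(\mathcal D_X/I_\sigma\mathcal D_X)[z^{-m_\sigma}]=\mathcal D_\sigma^*[\theta_{\sigma^\perp}]$, with $\theta_{\sigma^\perp}$ central. By Lemma 1.1 at the points of $S_\sigma$, the function $z^{m_\sigma}\xi_v$ vanishes on $\operatorname{Ch}(\mathcal M/I_\sigma\mathcal M)$ for $v\in\sigma^\perp$. Hence $\mathcal M_\sigma$ is coherent over $\mathcal D_\sigma^*$, and it is holonomic on $S_\sigma$.

A coherent $\mathcal D_W$-module which is holonomic outside a hypersurface has a holonomic localization [Ka78]. So $\iota_+\mathcal M_\sigma$ is holonomic. Its endomorphisms $\theta_v$, $v\in\sigma^\perp$, are thus locally algebraic. $\square$

**Definition 1.3.** A holonomic module $\mathcal M$ is *regular* if, in every chart and for every face $\sigma$, the modules $\mathcal B$ of Lemma 1.2 are regular. We denote by $D^b_{\rm rh}(\mathcal D_X)$ the full subcategory of $D^b(\mathcal D_X)$ of complexes with regular holonomic cohomology.

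Changing $\mu$ or the chart tensors $\mathcal B$ with a rank one connection with logarithmic poles. So it suffices to test regularity on charts covering $X$.

An *elementary module of type $\sigma$* is a twist of a lattice on $X_\sigma$.

**Lemma 1.4.** *Every holonomic module has locally a finite filtration with elementary quotients.*

**Proof.** Since $\mathcal D_{X,x}$ is Noetherian, it suffices to find a non-zero elementary submodule of a non-zero germ. Choose a non-zero coherent submodule $\mathcal E$ for which the ideal $\{p\in P;\ z^p\mathcal E=0\}$ is maximal. The kernel and the image of $z^p$ on $\mathcal E$ are submodules. By maximality, the ideal is the complement of a face $\sigma$, and $z^{m_\sigma}$ is injective on $\mathcal E$. So $\mathcal E\subset\mathcal E_\sigma$. By Lemma 1.2, the $\theta_v$ with $v\in\sigma^\perp$ have a non-zero common eigenspace in $\mathcal E$. This eigenspace is elementary. $\square$

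**Example 1.5.** The following three cases are typical.

1. An $\mathcal O_X$-coherent logarithmic connection is holonomic, and it is regular by Deligne's criterion.
2. Let $X=\mathbb C_y\times\mathbb C_z$ with boundary $z=0$. A lattice of the delta module of the parabola $y^2=z$ has characteristic variety $\{y^2=z,\ 2\xi+y\eta=0\}$ (Lemma B.1). It is holonomic, although its support is tangent to the boundary.
3. Let $X=\mathbb C^2$ with boundary $z_1z_2=0$. A lattice of the delta module of the diagonal has characteristic variety $\{z_1=z_2,\ \xi_1+\xi_2=0\}$. It is not holonomic at the origin.

## 2. Euler–Koszul complexes

We work in a chart. Let $\mathcal A$ be the ring obtained from $\mathcal O_W[\partial_y]$ by adjoining commuting variables $\theta_v$, which commute with $\partial_y$ and satisfy $[\theta_v,f]=\sum_i\langle v,m_i\rangle w_i\partial_{w_i}f$. Then $\mathcal D_X$ is a quotient of $\mathcal A$. The ring $\operatorname{gr}\mathcal A$ is regular, so coherent $\mathcal D_X$-modules are perfect over $\mathcal A$.

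Map $\mathcal A$ to $\mathcal D_W$ by $\theta_v\mapsto e_v=\sum_i\langle v,m_i\rangle\partial_{w_i}w_i$, and set
$$\mathcal M^\sharp=\mathcal D_W\otimes^L_{\mathcal A}\mathcal M,\qquad \mathbf E(\mathcal M)=\mathcal D_W\otimes_{\mathcal O_W[\partial_y]}\mathcal M .$$
The functor $\mathbf E$ is exact. The operators
$$s_v(Q\otimes u)=Q\otimes\theta_vu-Qe_v\otimes u$$
make $\mathbf E(\mathcal M)$ a $\mathcal D_W[s]$-module, where $\mathbb C[s]$ is the ring of polynomial functions on $P_{\mathbb C}$. It is coherent if $\mathcal M$ is.

The complex $\mathcal M(\lambda)^\sharp$ is the Koszul complex of $s+\lambda$ on $\mathbf E(\mathcal M)$, placed in non-positive degrees. In particular,
$$H^0(\mathcal M(\lambda)^\sharp)=\mathbf E(\mathcal M)/\mathfrak a_\lambda\mathbf E(\mathcal M),\qquad\mathfrak a_\lambda=(s+\lambda).$$

Put $\operatorname{DR}_X(\mathcal M)=\Omega_X^\bullet\otimes\mathcal M[n]$, with logarithmic forms. The definitions give the following three facts.

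- **(E1)** $\operatorname{DR}_W(\mathcal M^\sharp)=\operatorname{DR}_X(\mathcal M)$, since the $e_v$ kill the form $dy\wedge dw$ on the right. For a meromorphic module, $H^0(\mathcal B^\sharp)=\iota_+\mathcal B$.
- **(E2)** If $p=\sum a_im_i$, then $\mathcal M[z^{-p}]^\sharp=\mathcal M^\sharp[1/\prod w_i^{a_i}]$.
- **(E3)** If $I_\sigma\mathcal M=0$ and $v\in\sigma^\perp$, then $s_v=1\otimes\theta_v$. In particular, if $I\mathcal M=0$, then $\mathbf E(\mathcal M)=\iota_+\mathcal M$ with $s=\theta$.

**Lemma 2.1.** *Let $\mathcal C$ be the class of regular holonomic $\mathcal D_W$-modules, or the class consisting of $0$. Fix $\lambda$. The coherent $\mathcal D_W[s]$-modules $\mathcal Q$ with $\mathcal Q/\mathfrak a_\lambda\mathcal Q\in\mathcal C$ are stable under coherent subquotients and extensions. Their Koszul cohomology for $s+\lambda$ belongs to $\mathcal C$.*

**Proof.** Quotients and extensions are clear. Each $\mathcal Q/\mathfrak a_\lambda^a\mathcal Q$ belongs to $\mathcal C$. If $\mathcal Q'\subset\mathcal Q$, the Artin–Rees lemma for the central ideal $\mathfrak a_\lambda$ shows that $\mathcal Q'/\mathfrak a_\lambda\mathcal Q'$ is locally a subquotient of one of them. The Koszul cohomology modules are subquotients of sums of copies of $\mathcal Q$ and are killed by $\mathfrak a_\lambda$. $\square$

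We shall use Sabbah's theorem [Sa]. If $u$ is a germ of a section of a holonomic $\mathcal D_W$-module, there is a relation
$$b(t)\,uw^t\in\mathcal D_W[t]\,uw^{t+(1,\dots,1)},\qquad t=(t_1,\dots,t_k),$$
where $b$ is a product of affine forms whose linear parts lie in $\mathbb N^k\setminus\{0\}$.

**Lemma 2.2.** *Let $\mathcal N$ be a lattice of a regular meromorphic module $\mathcal B$ on $X_\sigma$, and set $\mathcal N_a=z^{-am_\sigma}\mathcal N$. For every $\lambda$, locally and for $a\gg0$, we have $\mathcal N_a(\lambda)^\sharp\simeq\mathcal B(\lambda)^\sharp$. Moreover $H^0(\mathcal B(\lambda)^\sharp)$ is regular holonomic.*

**Proof.** By (E3) all these complexes vanish unless $\lambda\in\sigma_{\mathbb C}$. The last assertion thus follows from (E1). For the first one we may replace $P$ by $\sigma$ and $W$ by the corresponding coordinate subspace, and assume $m=\sum m_i\neq0$.

Choose a linear map $\rho:P_{\mathbb C}\to\mathbb C^k$ with $\sum\rho_i(s)m_i=s$ and $\rho(m)=(1,\dots,1)$. We have Malgrange's isomorphism of $\mathcal D_W[s]$-modules
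$$\mathbf E(\mathcal B)\xrightarrow{\sim}(\iota_+\mathcal B)[s]\,w^{-\rho(s)},\qquad 1\otimes u\mapsto[u]\,w^{-\rho(s)}.$$
Indeed, the map is $s$-linear by the choice of $\rho$. In the monomial coordinates of Section 1, both sides are polynomial modules over $\mathcal B$ in $s$ and the derivatives normal to $S_\sigma$, and the map is triangular.

Apply Sabbah's theorem to finitely many generators of $\mathcal N$, and let $b$ be the product of the resulting polynomials. Then $b(-\rho(s))$ kills $\mathbf E(\mathcal N/z^m\mathcal N)$. Now
$$(\mathcal N_a/\mathcal N_{a-1})(\lambda)\simeq(\mathcal N/z^m\mathcal N)(\lambda-am),$$
and $b(\rho(\lambda)-(a,\dots,a))\ne0$ for $a\gg0$. So the system $\mathcal N_a(\lambda)^\sharp$ is stationary. Its limit is $\mathcal B(\lambda)^\sharp$. $\square$

**Proposition 2.3.** *A holonomic module $\mathcal M$ is regular if and only if $\mathcal M(\lambda)^\sharp$ has regular holonomic cohomology for all $\lambda$. Regular holonomic modules are stable under coherent subquotients, extensions and twists. A holonomic lattice of a regular meromorphic module is regular.*

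**Proof.** Let $\mathcal R$ be the class of coherent $\mathcal M$ such that all $H^0(\mathcal M(\lambda)^\sharp)$ are regular holonomic. By Lemma 2.1, this is equivalent to the condition in the statement, and $\mathcal R$ has the asserted stability properties. By Lemma 2.2 and the inclusion $\mathcal N\subset\mathcal N_a$, it contains every lattice of a regular meromorphic module.

Let $\mathcal M$ be regular. By (AR), an elementary subquotient of type $\sigma$ is a subquotient of some $\mathcal M/I_\sigma^a\mathcal M$. Hence it is a twist of a lattice of a regular module. Lemma 1.4 gives $\mathcal M\in\mathcal R$.

Conversely, let $\mathcal M\in\mathcal R$ be holonomic, and filter $\mathcal M/I_\sigma\mathcal M$ by Lemma 1.4. Only quotients $\mathcal N(\mu)$ of type $\sigma$ survive in $\mathcal M_\sigma$. For them $\mathcal N\in\mathcal R$, so $\iota_+(\mathcal N[z^{-m_\sigma}])=H^0(\mathcal N^\sharp)[1/w^\sigma]$ is regular. $\square$

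**Proposition 2.4.** *Let $\mathcal M$ be regular holonomic, and let $\Sigma$ be the finite set of eigenvalues of $\mathcal M/I\mathcal M$. If $-\lambda\notin\Sigma+P$, then $\operatorname{DR}_X(\mathcal M(\lambda))|_Y=0$.*

**Proof.** Let $\mathcal K_a$ be the Koszul complex of $w_1^a,\dots,w_k^a$ on $\mathcal M(\lambda)$. Its terms are sums of twists $\mathcal M(\lambda+p)$, $p\in P$, and its cohomology is killed by a power of $I$. By (AR), the eigenvalues of this cohomology lie in $\lambda+\Sigma+P$, which does not contain $0$. By (E3), $\mathcal K_a^\sharp=0$.

For $J\subset\{1,\dots,k\}$ put $w_J=\prod_{i\in J}w_i$. We have
$$0=R\mathcal Hom_{\mathcal D_W}(\mathcal K_a^\sharp,\mathcal D_W)=R\mathcal Hom_{\mathcal A}(\mathcal M(\lambda),\mathcal C_a),$$
where $\mathcal C_a=\bigoplus_Jw_J^{-a}\mathcal D_W$ is a subcomplex of the augmented Čech complex $\bigoplus_J\mathcal D_W[w_J^{-1}]$. The union of the $\mathcal C_a$ is the whole Čech complex, and $\mathcal M(\lambda)$ is perfect over $\mathcal A$. Passing to the limit, the algebraic local cohomology along $Y$ of the dual of $\mathcal M(\lambda)^\sharp$ vanishes.

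This dual is regular holonomic by Proposition 2.3. Hence $R\Gamma_Y$ of its de Rham complex vanishes. Verdier duality and (E1) give the result. $\square$

## 3. Constructible graded sheaves

We recall the objects introduced in [KN], [Og]. In a chart, $X_{\log}$ is a closed semianalytic subset of the inverse image of $W$ in $Y\times(\mathbb R_{\ge0}\times S^1)^k$, and $\tau$ is proper. Over $S_\sigma$ it is a trivial bundle with fiber the torus $T_\sigma=\operatorname{Hom}((P/\sigma)^{\rm gp},S^1)$.

The sheaf of exponents $\Lambda$ has stalk $P_{\mathbb C}/\sigma_{\mathbb C}$ over $S_\sigma$. A *graded sheaf* $F$ is a sheaf on the étalé space of $\Lambda$. It gives a sheaf $F_\lambda$ on $X_{\log}$ for each $\lambda\in P_{\mathbb C}$. The graded ring $\mathbb C^{\log}_X$ has stalk $\mathbb C[P/\sigma]/(K)$ over $S_\sigma$, with monomials $t^p$ of degree $-p$.

Thus a graded $\mathbb C^{\log}_X$-module has maps $t^p:F_\lambda\to F_{\lambda-p}$, equal to the identity over $U_p$. For $q\in P^{\rm gp}$ set $F(q)_\lambda=F_{\lambda+q}$, and put $F[t^{-p}]=\varinjlim_aF(-ap)$.

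Let $L_\lambda$ be the rank one local system on $X_{\log}$ spanned by the determinations of $z^\lambda$. It depends only on $\lambda$ modulo $P^{\rm gp}$. Set
$$F^\lambda=R\tau_*(F_\lambda\otimes L_\lambda^{-1}).$$
A complex $F$ is *monodromic* if the cohomology sheaves of each $F_\lambda\otimes L_\lambda^{-1}$ are locally constant on the fibers of $\tau$, with locally unipotent monodromy.

**Definition 3.1.** A bounded complex $F$ of graded $\mathbb C^{\log}_X$-modules is *constructible* if the following conditions hold locally, in charts.

- **(C1)** There is a finite complex analytic stratification $X=\bigsqcup Z$, refining the log strata, such that all $H^i(F)_\lambda$ are locally constant on each $\tau^{-1}Z$. The stalks of $H^i(F)$ are finitely generated over those of $\mathbb C^{\log}_X$.
- **(C2)** $F$ is monodromic.
- **(C3)** For all $p\in P$ and $\lambda\in P_{\mathbb C}$, the morphism $\varinjlim_aF^{\lambda-ap}\to Rj_{p*}j_p^{-1}F^\lambda$ is an isomorphism.

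A change of chart changes $L_\lambda$ by a local system which is locally trivial over $X$. So these conditions are intrinsic. They define a full triangulated subcategory $D^b_{\rm c}(\mathbb C^{\log}_X)$ of the derived category. Condition (C3) plays the role of Ogus's coherence condition.

**Definition 3.2.** A constructible complex $F$ is *perverse* if, for all $\sigma$ and $\lambda$, the complex $F_\lambda|_{\tau^{-1}S_\sigma}[-\dim T_\sigma]$ is locally the inverse image of a perverse sheaf on $S_\sigma$.

**Lemma 3.3.** *If $F$ is monodromic, possibly unbounded, and $(F^\lambda)_x=0$, then $F_\lambda$ vanishes on $\tau^{-1}(x)$.*

**Proof.** Use proper base change and integrate over one circle at a time. On a circle with monodromy $\gamma$, the cohomology is the cone of $\gamma-1$. An endomorphism which is locally nilpotent and bijective on cohomology forces the cohomology to vanish. $\square$

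For an open set $V\subset X$, write $\operatorname{Ext}^i_V(F,G)$ for morphisms of degree $i$ in the derived category of graded modules over $\tau^{-1}V$. Let $\mathcal H(F,G)$ be the complex on $X$ whose cohomology on $V$ is $\operatorname{Ext}^\bullet_V(F,G)$.

**Proposition 3.4.** *Let $F,G$ be constructible and $p\in P$. For every small relatively compact subanalytic open set $V$ in a chart,*
$$\varinjlim_a\operatorname{Ext}^i_V(F,G(-ap))\xrightarrow{\sim}\operatorname{Ext}^i_{V\cap U_p}(F,G).$$

**Proof.** We show that both sides equal $\operatorname{Ext}^i_V(F,G[t^{-p}])$.

(a) Let $Q$ be the cone of $G[t^{-p}]\to Rj_{p*}j_p^{-1}G$, where $j_p$ also denotes the inclusion of $\tau^{-1}U_p$. By (C3), all $Q^\lambda$ vanish.

For $V'\subset V$ open, let $C_{V',\lambda}$ be the free module on the sheaf $L_\lambda|_{\tau^{-1}V'}$, placed in degree $\lambda$ and extended by zero. It is monodromic, and
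$$R\operatorname{Hom}(C_{V',\lambda},Q')=R\Gamma(V';Q'^\lambda)$$
for any $Q'$. By Bousfield localization, there is a triangle $F'\to F\to F''\xrightarrow{+1}$ in which $F'$ belongs to the localizing subcategory generated by the $C_{V',\lambda}$, and all $F''^\lambda$ vanish. Then $F'$ and $F''$ are monodromic, so $F''=0$ by Lemma 3.3. Hence $R\operatorname{Hom}_V(F,Q)=0$. This identifies the right-hand side.

(b) Choose a finite triangulation of $\tau^{-1}\overline V$ compatible with $\tau^{-1}V$ and with stratifications for $F$ and $G$. For a simplex $\Delta\subset\tau^{-1}V$, let $C_{\Delta,\lambda}$ be the free module on the constant sheaf of the open star of $\Delta$, placed in degree $\lambda$. If the cohomology sheaves of a bounded complex $G'$ are constant on the simplices, then
$$\operatorname{Ext}^i_V(C_{\Delta,\lambda},G')=H^i(G'_\lambda)_\Delta$$
by [KS, §8.1]. This commutes with the limit of the $G(-ap)$.

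The stalks of $\mathbb C^{\log}_X$ are Noetherian. By (C1), each $H^i(F)$ therefore has a left resolution by finite sums of modules $C_{\Delta,\lambda}$. The complexes $G(-ap)$ are uniformly bounded, so only finitely many terms of these resolutions contribute to a given Ext group. This identifies the left-hand side. $\square$

## 4. The graded de Rham functor

Let $\mathcal O_X^{\log}$ be the sheaf on $X_{\log}$ obtained by adjoining the logarithms of the $z^p$ to $\tau^{-1}\mathcal O_X$. Over $S_\sigma$ its stalks are polynomial rings in $\dim T_\sigma$ variables over those of $\mathcal O_X$. The functor of [Og], [Ko] is given in a chart by
$$\Phi(\mathcal M)_\lambda=\big(\Omega_X^\bullet\otimes\mathcal O_X^{\log}\otimes\mathcal M(\lambda)\big)[n]\otimes_{\mathbb C}L_\lambda ,$$
where the first two tensor products are over $\tau^{-1}\mathcal O_X$, and $t^p$ acts by $z^p$. It has finite amplitude, its values are monodromic, and $\Phi(\mathcal M(q))=\Phi(\mathcal M)(q)$ for $q\in P^{\rm gp}$.

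Monodromy acts on polynomials in the logarithms by translations. This module has invariants $\mathbb C$ and no higher cohomology. Hence
$$\Phi(\mathcal M)^\lambda=\operatorname{DR}_X(\mathcal M(\lambda)).\tag{4.1}$$
Let $\mathcal N$ be a $\mathcal D_{X_\sigma}$-module. The Poincaré lemma for these polynomials shows that, over $U_\sigma$, the complex $\Phi(\mathcal N(-\lambda))$ is concentrated in the degree $\lambda$ modulo $\sigma_{\mathbb C}$, and
$$\Phi(\mathcal N(-\lambda))_\lambda=\tau^{-1}\operatorname{DR}_{S_\sigma}(\mathcal N|_{S_\sigma})[\dim T_\sigma]\otimes L_\lambda.\tag{4.2}$$

Finite generation of the stalks in the next statement is due to Koppensteiner [Ko]. We include a proof in the regular case.

**Proposition 4.1.** *The functor $\Phi$ sends $D^b_{\rm rh}(\mathcal D_X)$ to $D^b_{\rm c}(\mathbb C^{\log}_X)$. Moreover, $H^i\mathcal M=0$ if and only if the $i$-th perverse cohomology of $\Phi(\mathcal M)_\lambda|_{\tau^{-1}S_\sigma}[-\dim T_\sigma]$ vanishes for all $\sigma$ and $\lambda$, in all charts.*

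**Proof.** Let $\mathcal M$ be a regular holonomic module, let $\Sigma$ be as in Proposition 2.4, and fix $\lambda$. The eigenvalues of $I^a\mathcal M/I^{a+1}\mathcal M$ are sums of an element of $\Sigma$ and $a$ non-zero elements of $P$. For $a\gg0$, Proposition 2.4, formula (4.1) and Lemma 3.3 thus give $\Phi(I^a\mathcal M)_\lambda=0$ over $Y$. So, over $Y$,
$$\Phi(\mathcal M)_\lambda\simeq\Phi(\mathcal M/I^a\mathcal M)_\lambda .$$
By (4.2), this is a finite extension of complexes $\tau^{-1}\operatorname{DR}_Y(\mathcal N)[r]\otimes L_\lambda$, where $\mathcal N$ is holonomic and $\operatorname{Ch}(\mathcal N)\subset\operatorname{Ch}(\mathcal M/I\mathcal M)$.

The same holds on every log stratum. The Lagrangian set $\operatorname{Ch}(\mathcal M/I_\sigma\mathcal M)|_{S_\sigma}$ is locally a finite union of conormal varieties of subvarieties whose closures in $X$ are analytic. Take a Whitney stratification compatible with all these subvarieties and with the log strata. By Kashiwara's constructibility theorem, it satisfies the first part of (C1), simultaneously for all $\lambda$.

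Let $C$ be the stalk of $\Phi(\mathcal M)$ at a point over $Y$. Its cohomology lives in degrees $-\Sigma-P$. The Koszul complex of $t^{m_1},\dots,t^{m_k}$ on $C$ is a stalk of $\Phi$ of the Koszul complex of $w_1,\dots,w_k$ on $\mathcal M$. By (4.2), it has finite dimensional total cohomology. The graded Nakayama lemma shows that the top cohomology of $C$ is finitely generated. Truncating and repeating proves the same for all cohomology modules. This gives (C1).

By (4.1), (E1) and (E2), the left-hand side of (C3) is the de Rham complex of a localization of $\mathcal M(\lambda)^\sharp$. So (C3) follows from Proposition 2.3 and the classical comparison theorem.

We have also shown that $\Phi(\mathcal M)$ is perverse. Suppose $\mathcal M\ne0$, and take a stratum which is maximal among those meeting its support. Near this stratum $\mathcal M$ is locally killed by a power of the ideal of the stratum. So $\Phi(\mathcal M)\ne0$ by (4.2). The assertions for complexes follow by truncation. $\square$

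**Theorem 4.2.** *For $\mathcal M,\mathcal N\in D^b_{\rm rh}(\mathcal D_X)$, the morphism*
$$R\mathcal Hom_{\mathcal D_X}(\mathcal M,\mathcal N)\to\mathcal H(\Phi\mathcal M,\Phi\mathcal N)$$
*is an isomorphism. In particular, $\Phi$ is fully faithful over every open subset of $X$.*

**Proof.** Let $H(\mathcal M,\mathcal N)$ be the cone. We may assume that $\mathcal M$ and $\mathcal N$ are modules, and work in a chart.

(a) Suppose first that $I\mathcal N=0$. Give $Y$ the induced idealized log structure. Its ring of operators is $\mathcal D_Y[\theta]$, its Kato–Nakayama space is $Y\times T$ with $T=T_{\{0\}}$, and its ring $\mathbb C^{\log}$ is $\mathbb C$.

Compute $\mathcal M'=\mathbb C\otimes_R^L\mathcal M$ with a graded free resolution of $\mathbb C$. Its terms are finite sums of twists of $\mathcal M$. So $\mathcal M'$ is bounded above, has regular holonomic cohomology, and $\Phi\mathcal M'=\mathbb C\otimes^L_R\Phi\mathcal M$ over $Y$. Thus $\Phi$ commutes with both extension and restriction of scalars. By adjunction, we may replace $(X,\mathcal M)$ by $(Y,\mathcal M')$.

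Only finitely many cohomology modules of $\mathcal M'$ matter in each degree. By Lemma 1.1, we are reduced to modules $\mathcal M_0\boxtimes\mathbb C_\mu$ and $\mathcal N_0\boxtimes\mathbb C_\nu$. Here $\mathcal M_0,\mathcal N_0$ are regular holonomic on $Y$, and $\theta$ acts by $\mu$ on $\mathbb C_\mu$.

If $\mu\neq\nu$, both sides vanish. If $\mu=\nu$, the morphism is the tensor product of the classical Riemann–Hilbert isomorphism on $Y$ and the algebra homomorphism
$$\operatorname{Ext}^\bullet_{\mathbb C[\theta]}(\mathbb C_\mu,\mathbb C_\mu)\to H^\bullet(T;\mathbb C).$$
The latter is bijective in degree one, because the exponential identifies commuting nilpotent operators with commuting unipotent ones. Both algebras are exterior algebras on their degree one part. So it is an isomorphism.

(b) In general, we use induction on the largest dimension of a log stratum meeting $\operatorname{supp}\mathcal N$. By Lemma 1.4 we may assume that $\mathcal N$ is elementary, of type $\sigma$. Put $m=m_\sigma$ and $j=j_m$.

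The maps $\mathcal N\to\mathcal N(-am)$ are injective, with cokernels supported on smaller strata. By induction,
$$H(\mathcal M,\mathcal N)\simeq\varinjlim_aH(\mathcal M,\mathcal N(-am)).$$
We claim that this limit is $Rj_*j^{-1}H(\mathcal M,\mathcal N)$. On the topological side, this is Proposition 3.4. On the $\mathcal D$-module side, coherence of $\mathcal M$ shows that the limit is
$$R\mathcal Hom_{\mathcal D_X}(\mathcal M,\mathcal N[z^{-m}])=R\mathcal Hom_{\mathcal D^*_\sigma[\theta_{\sigma^\perp}]}\big(\mathbb C[\sigma^{\rm gp}]\otimes^L_R\mathcal M,\ \mathcal N[z^{-m}]\big).$$
As in (a), the cohomology modules of the first argument are finite extensions of twists of regular meromorphic modules. For two such twists, $R\mathcal Hom$ is the tensor product of a complex as in (1.1) with a finite dimensional complex of vector spaces. So the claim follows from (1.1).

Finally, $j^{-1}H(\mathcal M,\mathcal N)=0$ by (a), applied at the points of $S_\sigma$. $\square$

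## 5. Holonomic lattices

In this section $K=\emptyset$. Let $j:X^*\hookrightarrow X$ be the open stratum. Let $G$ be a bounded complex on $X^*$ which is constructible for an analytic stratification of $X$.

**Definition 5.1.** We say that $G$ has *discrete exponents* if every point of $X$ is the center of a chart in which
$$\{\lambda\in P_{\mathbb C};\ Rj_*(G\otimes L_\lambda^{-1})|_Y\ne0\}$$
is countable.

For the constant sheaf of the diagonal in Example 1.5(3), this set at the origin is $\{\lambda_1+\lambda_2\in\mathbb Z\}$. So the exponents are not discrete.

**Theorem 5.2.** *The complex $G$ has discrete exponents if and only if the lattices of the regular meromorphic modules corresponding to its perverse cohomology sheaves are holonomic.*

**Proof.** Put $m=\sum m_i$. Suppose that $G$ is perverse and has a holonomic lattice $\mathcal N$. This lattice is regular by Proposition 2.3. By (4.1) and (C3),
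$$Rj_*(G\otimes L_\lambda^{-1})=\varinjlim_a\operatorname{DR}_X(\mathcal N(\lambda-am)).$$
By Proposition 2.4, this vanishes on $Y$ unless $-\lambda\in\Sigma+P^{\rm gp}$. This proves one implication.

For the converse, it suffices to treat the top perverse cohomology sheaf of $G$. Indeed, that sheaf will then have discrete exponents by the first part, and so will the remaining truncation of $G$. Let $\mathcal B$ be the corresponding meromorphic module and $\mathcal N$ a lattice. We work in a chart as in Definition 5.1, and show that $\dim\operatorname{Ch}(\mathcal N)|_Y\le d$. We may assume $r>0$.

*Step 1: the operators $\theta_v$ are locally algebraic on $\mathcal E=\mathcal N/I\mathcal N$.*

Suppose that $\mathcal E/(\theta+\lambda)\mathcal E$ is non-zero at a point of $Y$, and work near this point. By Lemma 2.2, choose $a$ with $\mathcal N_a(\lambda)^\sharp\simeq\mathcal B(\lambda)^\sharp$. By (AR), $\mathcal E$ is a subquotient of some $\mathcal E'=\mathcal N_a/I^b\mathcal N_a$.

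By (E3), $\mathbf E(\mathcal E)/\mathfrak a_\lambda\mathbf E(\mathcal E)\ne0$. Lemma 2.1, with the zero class, gives $H^0(\mathcal E'(\lambda)^\sharp)\neq0$. This module is supported on $Y$ and is a quotient of
$$H^0(\mathcal N_a(\lambda)^\sharp)=\iota_+\mathcal B(\lambda).$$
The functor $Rj_*$ is exact for the perverse $t$-structures, since it corresponds to localization. So the top perverse cohomology of $Rj_*(G\otimes L_\lambda^{-1})$ has a non-zero quotient supported on $Y$. Therefore this complex does not vanish on $Y$.

By hypothesis, only countably many $\lambda$ occur. Lemma A.1 gives, after shrinking, non-zero polynomials $b_i$ with $b_i(\theta_i)\mathcal E=0$, where $\theta_1,\dots,\theta_r$ is a basis of the $\theta_v$.

*Step 2: the dimension estimate.*

Let $q\in\operatorname{Ch}(\mathcal N)|_Y$. By Lemma B.1(i), there is a holomorphic arc in $\operatorname{Ch}(\mathcal N)$ starting at $q$, whose other points lie over $X^*$. The orders of the $z^p$ along this arc define a linear form $\ell:P^{\rm gp}\to\mathbb Z$, positive on $P\setminus\{0\}$.

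The monoid $\{\ell\ge0\}$ defines a toric morphism $\pi:X'\to X$, with $X'$ open in $Y\times(\mathbb C^*)^{r-1}\times\mathbb C$. Its boundary is the smooth divisor $E=\{\zeta=0\}$, where $\zeta$ is the last coordinate. The logarithmic cotangent bundle of $X'$ is the pull-back of that of $X$. So the arc lifts, and it starts at a point $q'$ lying over $E$ and mapping to $q$.

The image $\mathcal N'$ of $\pi^*\mathcal N$ in $\pi^*\mathcal B$ is a lattice of a regular meromorphic module. By Lemma B.1,
$$q'\in C_\ell:=\operatorname{Ch}(\mathcal N')|_E=\operatorname{Ch}(\mathcal N'/\zeta\mathcal N'),\qquad\dim C_\ell=n-1 .$$
By Lemma 1.1, $C_\ell$ is a conic Lagrangian subset of $T^*E$.

Since $I\mathcal O_{X'}\subset(\zeta)$, the module $\mathcal N'/\zeta\mathcal N'$ is a quotient of $\mathcal O_E\otimes_{\mathcal O_Y}\mathcal E$. The latter is generated by sections killed by all the $b_i(\theta_i)$. Hence $C_\ell\subset\{\xi=0\}$. The form $\eta\,dy$ therefore vanishes on $C_\ell$, and the projection $C_\ell\to T^*Y$ has rank at most $d$ on smooth pieces.

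There are countably many $\ell$, and the images of the $C_\ell$ cover the analytic set $\operatorname{Ch}(\mathcal N)|_Y$. So this set has dimension at most $d$. $\square$

## 6. The Riemann–Hilbert correspondence

We return to an arbitrary $X$. Let $F$ be constructible, and fix a chart at $x$.

**Lemma 6.1.** *Let $\sigma$ be maximal among the faces such that $S_\sigma$ meets the support of $F$ arbitrarily near $x$. After shrinking $X$, the restriction $F|_{U_\sigma}$ is a finite iterated extension of shifts of complexes $\Phi(\mathcal N)|_{U_\sigma}$, with $\mathcal N$ regular holonomic and elementary of type $\sigma$.*

**Proof.** Put $S=S_\sigma$. After shrinking, $F|_{U_\sigma}$ is supported over $S$. For $p\notin\sigma$, condition (C3) and Lemma 3.3 give $F[t^{-p}]=0$ over $S$. By (C1), the stalks over $S$ therefore have finite dimensional total cohomology. After shrinking again, only finitely many degrees in $P_{\mathbb C}/\sigma_{\mathbb C}$ occur.

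Filter by the real part of a linear form which is positive on $(P/\sigma)\setminus\{0\}$. This exhibits $F|_{U_\sigma}$ as a finite extension of the complexes $F_\lambda|_{\tau^{-1}S}$, each placed in a single degree, on which the $t^p$ with $p\notin\sigma$ act by zero. Fix $\lambda$ and set
$$B=(F_\lambda\otimes L_\lambda^{-1})|_{\tau^{-1}S},\qquad G=R\tau_*B=F^\lambda|_S .$$

We check that $G$ has discrete exponents on $X_\sigma$. For $\nu\in\sigma_{\mathbb C}$ we have $G\otimes L_\nu^{-1}=F^{\lambda+\nu}|_S$. By (C3), its direct image is $\varinjlim_aF^{\lambda+\nu-am_\sigma}$. Let $\sigma'\subset\sigma$ be a face. By (C1), this limit vanishes on $S_{\sigma'}$ unless $\lambda+\nu$ belongs to one of finitely many cosets of $P^{\rm gp}+\sigma'_{\mathbb C}$. Only countably many $\nu\in\sigma_{\mathbb C}/\sigma'_{\mathbb C}$ remain, as required.

Let $\mathcal S$ be the class of perverse sheaves on $S$ whose regular meromorphic modules have holonomic lattices. By Lemma B.1(i), it is stable under subquotients and extensions. By Theorem 5.2, it contains the perverse cohomology of $G$.

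Now $B$ is a complex on $S\times T_\sigma$, locally constant along $T_\sigma$. Its perverse cohomology objects are perverse sheaves on $S$ with an action of $\pi_1(T_\sigma)$, and this action is unipotent by (C2). Let $B_0$ be the lowest non-zero one. Its invariants form the lowest perverse cohomology of $G$, so they belong to $\mathcal S$.

Filter $B_0$ by the kernels of the powers of the augmentation ideal. Each quotient embeds in a finite sum of copies of the invariants. Hence $B_0$ is a finite extension of objects $\tau^{-1}G_0$ with $G_0\in\mathcal S$. Since $R\tau_*\tau^{-1}G_0=G_0\otimes H^\bullet(T_\sigma)$, the direct image of the remaining truncation of $B$ again has perverse cohomology in $\mathcal S$. By induction, $B$ is a finite extension of shifts of such objects $\tau^{-1}G_0$.

A lattice $\mathcal N_0$ for $G_0$ is holonomic, and it is regular by Proposition 2.3. Formula (4.2), applied to $\mathcal N_0(-\lambda)$, completes the proof. $\square$

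**Theorem 6.2.** *Let $X$ be a smooth idealized log analytic space. The functor*
$$\Phi:D^b_{\rm rh}(\mathcal D_X)\to D^b_{\rm c}(\mathbb C^{\log}_X)$$
*is an equivalence. It identifies regular holonomic modules with perverse complexes.*

**Proof.** By Proposition 4.1 and Theorem 4.2, only essential surjectivity remains.

(a) We first work with germs at $x$. We use induction on the set of faces contained in some face whose stratum meets the support of $F$ arbitrarily near $x$. Take $\sigma$ as in Lemma 6.1.

Let $\mathcal M\in D^b_{\rm rh}(\mathcal D_X)$ and let $F'$ be constructible. By Proposition 3.4, any morphism $\Phi\mathcal M\to F'$ over $U_\sigma$ extends to a morphism
$$\Phi(\mathcal M(am_\sigma))\to F'\tag{6.1}$$
for some $a$. If $F'$ is in the image of $\Phi$, the extension comes from a morphism in $D^b_{\rm rh}(\mathcal D_X)$, by Theorem 4.2. Hence the complexes $\Phi(\mathcal M)|_{U_\sigma}$, with $\mathcal M$ supported in $X_\sigma$, are stable under cones. By Lemma 6.1, $F|_{U_\sigma}$ is one of them.

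Extend the resulting isomorphism as in (6.1), with $F'=F$. The cone is constructible and vanishes over $U_\sigma$, and its set of faces is strictly smaller. By induction it lies in the image of $\Phi$. By full faithfulness, so does $F$.

(b) There is now an open covering on which $F\simeq\Phi(\mathcal M_\alpha)$. By Proposition 4.1, the cohomological degrees of the $\mathcal M_\alpha$ are uniformly bounded. Let $i$ be the least one which occurs.

Theorem 4.2 gives isomorphisms between the $\mathcal M_\alpha$ on overlaps, satisfying the cocycle condition. So the $H^i(\mathcal M_\alpha)$ glue to a regular holonomic module $\mathcal N$. Again by Theorem 4.2, the complex $\mathcal H(\Phi\mathcal N[-i],F)$ has no cohomology in negative degrees. Hence the local morphisms $\Phi\mathcal N[-i]\to F$ glue.

The cone corresponds locally to complexes with a shorter range of degrees. Induction on this range and full faithfulness finish the proof. $\square$

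## 7. The algebraic case

Let $X$ be a smooth idealized log scheme of finite type over $\mathbb C$. Étale locally it has the form
$$W\times_{\mathbb A^{d+k}}(\mathbb A^d\times A_{P,K}),$$
with $W$ affine and étale over $\mathbb A^{d+k}$. We read Definition 1.3 with algebraic regular holonomic modules on the $S_\sigma$. Regularity at infinity is thus included, and the condition is étale local. In Definition 3.1 we require the stratifications to be algebraic.

**Theorem 7.1.** *The functor $\mathcal M\mapsto\Phi(\mathcal M^{\rm an})$ is an equivalence from algebraic regular holonomic complexes on $X$ to algebraically constructible complexes on $X_{\log}$. It identifies modules with perverse complexes.*

**Proof.** First let $X$ be an affine chart as above. The arguments from Lemma 1.1 to Proposition 2.3 apply to algebraic modules without change, using the algebraic form of Sabbah's theorem. The filtrations now exist on all of $X$.

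In particular, $\mathcal M^{\rm an}$ is regular holonomic if $\mathcal M$ is. The stratification in Proposition 4.1 can be chosen algebraic. Proposition 3.4 holds for $V=X(\mathbb C)$, because $X_{\log}$ is semialgebraic and we can use a finite triangulation of a compactification.

For full faithfulness, follow the proof of Theorem 4.2 with global $R\operatorname{Hom}$. In part (b), we now have directly
$$\varinjlim_a\operatorname{Ext}^i_{\mathcal D_X}(\mathcal M,\mathcal N(-am_\sigma))=\operatorname{Ext}^i_{\mathcal D_{U_\sigma}}(\mathcal M,\mathcal N).$$
Proposition 3.4 is the corresponding topological statement. Part (a) applies on $S_\sigma$, with the classical algebraic Riemann–Hilbert correspondence.

For essential surjectivity, follow Lemma 6.1 on all of $X$. The perverse sheaves $G_0$ are algebraically constructible, so they come from algebraic regular holonomic modules on $S_\sigma$. Choose algebraic lattices on $X_\sigma$. They are holonomic, since their analytifications are so by Theorem 5.2. They are regular by the algebraic form of Proposition 2.3. Part (a) of the proof of Theorem 6.2 now applies.

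For general $X$, take an étale covering by charts. Full faithfulness descends by the Čech spectral sequence. Part (b) of the proof of Theorem 6.2 applies to this covering, by étale descent of coherent $\mathcal D_X$-modules. The last assertion follows from Proposition 4.1. $\square$

## Appendix

### A. Modules with countable spectrum

**Lemma A.1.** *Let $\mathcal E$ be a coherent $\mathcal D_Y[\theta_1,\dots,\theta_r]$-module, with central variables $\theta_i$. Suppose that*
$$\{\mu\in\mathbb C^r;\ \mathcal E/(\theta-\mu)\mathcal E\ne0\}$$
*is countable. Then each $\theta_i$ is locally algebraic on $\mathcal E$. In particular, $\mathcal E=0$ if the set is empty.*

**Proof.** We use induction on $r$, the case $r=0$ being trivial. The induction hypothesis gives $\mathcal E/(\theta_1-c)\mathcal E=0$ for all but countably many $c\in\mathbb C$.

Near a compact polydisc $\Delta$, choose a good filtration with $\theta$ of order zero, such that $F_{-1}\mathcal E=0$ and $F_0\mathcal E$ generates $\mathcal E$. The ring $\mathcal O(\Delta)[\theta,\eta]$ is Noetherian. So $\theta_1-c$ is injective on $\operatorname{gr}\mathcal E$ over $\Delta$ for all but finitely many $c$. For these $c$, the module $F_0\mathcal E/(\theta_1-c)F_0\mathcal E$ embeds in $\mathcal E/(\theta_1-c)\mathcal E$.

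Thus $\theta_1$ takes only countably many values on the support of $F_0\mathcal E$ in $\Delta^\circ\times\mathbb C^r$. It is therefore constant on each irreducible component. The closure of this support in $\Delta^\circ\times\mathbb P^r$ is analytic and proper over $\Delta^\circ$. So only finitely many components meet the inverse image of a smaller polydisc.

By the Nullstellensatz, a non-zero polynomial in $\theta_1$ kills $F_0\mathcal E$ there, and hence kills $\mathcal E$. The same argument applies to each $\theta_i$. $\square$

### B. Characteristic varieties of lattices

We use the following theorem of Ginzburg [Gi, Appendix A], proved in the analytic setting by Wu [Wu21, Theorem 1.6]. On a complex manifold with a normal crossing divisor, the characteristic cycle of a lattice of a regular holonomic module is the closure, in the logarithmic cotangent bundle, of its characteristic cycle outside the divisor.

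**Lemma B.1.** *Assume $K=\emptyset$, and let $\mathcal N$ be a lattice of a regular meromorphic module $\mathcal B$ on $X$.*

*(i) $\operatorname{Ch}(\mathcal N)$ is the closure of $\operatorname{Ch}(\mathcal N|_{X^*})$.*

*(ii) If $X$ is a manifold whose boundary is a smooth divisor $\{\zeta=0\}$, then $\operatorname{Ch}(\mathcal N/\zeta\mathcal N)=\operatorname{Ch}(\mathcal N)\cap\{\zeta=0\}$.*

**Proof.** (i) Let $\pi:X'\to X$ be a projective toric resolution. Then $\pi^*\mathcal D_X=\mathcal D_{X'}$. The image $\mathcal N'$ of $\pi^*\mathcal N$ in $\pi^*\mathcal B$ is a lattice, and it inherits a good filtration from a local good filtration of $\mathcal N$. Since $\mathcal N$ has no torsion along the boundary, $\mathcal N\subset\pi_*\mathcal N'$.

Filter $\mathcal N$ by $\mathcal N\cap\pi_*F_a\mathcal N'$. Then $\operatorname{gr}\mathcal N\subset\pi_*\operatorname{gr}\mathcal N'$. By Grauert's theorem, the latter is coherent over $\operatorname{gr}\mathcal D_X$, and it is supported on the image of $\operatorname{Ch}(\mathcal N')$. So the new filtration is good, and $\operatorname{Ch}(\mathcal N)$ lies in this image. Ginzburg's theorem on $X'$ gives the result.

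(ii) By (i), $\operatorname{Ch}(\mathcal N)$ has pure dimension $n$ and no component in $\{\zeta=0\}$. Consider the spectral sequence of the filtered complex $\mathcal N\xrightarrow{\zeta}\mathcal N$, whose differential is injective. In dimension $n-1$, it identifies the cycle of $\operatorname{gr}(\mathcal N/\zeta\mathcal N)$ with the cycle of the cokernel of $\zeta$ on $\operatorname{gr}\mathcal N$ minus the cycle of its kernel.

This difference is the intersection of the characteristic cycle of $\mathcal N$ with the divisor $\{\zeta=0\}$. It is effective, with support $\operatorname{Ch}(\mathcal N)\cap\{\zeta=0\}$. This proves one inclusion, and the other is clear. $\square$
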